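\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ri}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\X}{\mathsf X}
\newcommand{\z}{\mathsf z}
\newcommand{\q}{\mathsf q}
\newcommand{\hi}{\hat\imath}
\newcommand{\hD}{\hat D}
\newcommand{\hb}{\hat\beta}
\newcommand{\tS}{\tilde S}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Arg}{Arg}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
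\title{Sharp Logarithmic Rigidity of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of the normalized adjacency matrix of a random $d$-regular graph, with $d\ge3$ fixed. Let $\gamma_i$ be the quantiles of the Kesten--McKay density $\varrho_d$. We prove that, in probability,
\[
\frac1{\log N}\max_{2\le i\le N}\pi N\varrho_d(\gamma_i)|\lambda_i-\gamma_i|\longrightarrow\sqrt2 .
\]
This replaces the factor $N^{o(1)}$ in the rigidity theorem of Huang, McKenzie and Yau by its exact asymptotic value, over the whole spectrum. We also show that the eigenvalue counting function is uniformly within $O(\log N)$ of its Kesten--McKay value, outside an event of probability smaller than any given power of $N$. The proof exposes the edges one at a time and follows a scattering matrix indexed by the unmatched half-edges.
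\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $d\ge3$, and let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices, with $Nd$ even. We write $\lambda_1=d/\sqrt{d-1}\ge\lambda_2\ge\dots\ge\lambda_N$ for the eigenvalues of $A/\sqrt{d-1}$. Their empirical distribution converges to the Kesten--McKay law \cite{McKay}, with density
\[
\varrho_d(x)=\Big(1+\frac1{d-1}-\frac{x^2}d\Big)^{-1}\frac{\sqrt{(4-x^2)_+}}{2\pi}.
\]
Define the classical locations $\gamma_i$, and the distance $\hi$ of an index from the ends, by
\[
\int_{\gamma_i}^2\varrho_d=\frac{i-1/2}N,\qquad \hi=\min\{i,N+1-i\}.
\]
The typical spacing near $\gamma_i$ is $(N\varrho_d(\gamma_i))^{-1}\asymp N^{-2/3}\hi^{-1/3}$. The rigidity problem asks by how many spacings an eigenvalue can miss its classical location.

Friedman \cite{Friedman} proved that the nontrivial eigenvalues stay within $o(1)$ of $[-2,2]$. Huang and Yau \cite{HY}, following their work with Bauerschmidt \cite{BHY}, obtained $|\lambda_i-\gamma_i|\le N^{-c}$. Huang, McKenzie and Yau \cite{HMY1,HMY2} then showed that with probability at least $1-N^{-1+o(1)}$,
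\begin{equation}\label{e:HMY}
|\lambda_i-\gamma_i|\le N^{o(1)}N^{-2/3}\hi^{-1/3},\qquad 2\le i\le N.
\end{equation}
Local universality has since been established, at the edge in \cite{HMY2} and in the bulk in \cite{OAI,HHW}. To our knowledge, \eqref{e:HMY} has remained the best uniform rigidity estimate. Our first result identifies the factor $N^{o(1)}$.

\begin{theorem}\label{t:main}
Fix $d\ge3$. As $N\to\infty$,
\begin{equation}\label{e:LLN}
\frac1{\log N}\max_{2\le i\le N}\pi N\varrho_d(\gamma_i)|\lambda_i-\gamma_i|\longrightarrow\sqrt2\quad\text{in probability}.
\end{equation}
Moreover, for every $\eta>0$, with probability $1-o(1)$,
\begin{equation}\label{e:profile}
\pi N\varrho_d(\gamma_i)|\lambda_i-\gamma_i|\le\sqrt2\log\hi+\eta\log N\qquad\text{for all }2\le i\le N.
\end{equation}
\end{theorem}

The constant $\sqrt2$ is the one found for the bulk of the Gaussian Orthogonal Ensemble in \cite{BLZ}. We obtain Theorem \ref{t:main} by studying the centered counting function
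\[
\cD(E)=\pi\Big(\#\{j:\lambda_j>E\}-N\int_E^\infty\varrho_d\Big),\qquad \|\cD\|=\sup_{E\in\mathbb R}|\cD(E)|.
\]
For it we also prove a Gaussian tail bound.

\begin{theorem}\label{t:count}
Fix $d\ge3$.
\begin{enumerate}
\item[(i)] For every fixed $x>0$, we have $\P(\|\cD\|>x\log N)\le N^{1-x^2/2+o(1)}$. Consequently, for every $\mathfrak C>0$ there is $C$ such that for large $N$, with probability at least $1-N^{-\mathfrak C}$,
\[
|\lambda_i-\gamma_i|\le C(\log N)N^{-2/3}\hi^{-1/3}\qquad\text{whenever }\hi\ge C\log N.
\]
\item[(ii)] For every nonempty open interval $I\subset(-2,2)$, both $\sup_I\cD/\log N$ and $\sup_I(-\cD)/\log N$ converge to $\sqrt2$ in probability.
\end{enumerate}
\end{theorem}

Some restriction on $i$ is needed in (i). With probability at least a fixed power of $1/N$ the graph has a component $K_{d+1}$, and then $\lambda_2=\lambda_1$.

The proof of Theorem \ref{t:count} uses no earlier local law or rigidity estimate. For Theorem \ref{t:main} we import one spectral result, to handle eigenvalues outside $[-2,2]$. By \cite[Theorem 1.2]{HMY2},
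\begin{equation}\label{e:tight}
N^{2/3}(\lambda_2-2)\quad\text{and}\quad N^{2/3}(\lambda_N+2)\quad\text{are tight}.
\end{equation}

\subsection{Proof ideas}

\subsubsection{Strategy}
We generate the graph from a uniform matching $J$ of half-edges. By the Ihara--Bass formula, $\cD(E)$ is essentially the argument of $\det(I-JS)$ for a deterministic matrix $S$. When an edge $\{a,b\}$ is revealed, a Schur complement extracts the factor $(1-S_{ab})^2-S_{aa}S_{bb}$ and leaves a determinant of the same form on the unmatched half-edges.

The Schur complement preserves the inequality $S^*S\le I+\beta\Im S$, where $\beta\asymp1/\varrho_d(E)$. This inequality plays the role of the Ward identity, and it remains useful on the real axis. If $n$ half-edges are left and the diagonal of $S$ is small, it shows that $|S_{ab}|^2$ has mean at most about $1/n$. The argument of the determinant is then close to a martingale with increments $-2\Im S_{ab}$ and total variance $\log N$. The trivial eigenvalue is removed by arranging $S\one=\one$, which is preserved as well.

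\subsubsection{Technical ideas}
To obtain the constant, every error must be $o(\log N)$ outside an event of probability $N^{-\mathfrak C}$. We achieve this by \emph{discarding} each edge whose Schur complement would make a monitored quantity jump. A discard is a perturbation of bounded rank, so it costs $O(1)$, and the number of discards has Poisson tails.

The natural time variable is $\nu=n/\beta^2$. For $\nu\gg\log N$ we control the diagonal of $S$ in $\ell^2$. For $\nu$ near $\log N$ we use a smoothed $\ell^1$ norm, which is almost monotone along every path. This suffices in the bulk. Near the spectral edges many half-edges are still unmatched at that point. There we show that the rows of $S$ have become short on average, and we finish by exposing the heaviest rows first.

\subsection{Related Work}
Rigidity of Wigner matrices up to $N^{o(1)}$ is due to Erd\H os, Yau and Yin \cite{EYY}. The sharp constant was found by Claeys, Fahs, Lambert and Webb \cite{CFLW} for unitary invariant ensembles, and by Bourgade, Lopatto and Zeitouni \cite{BLZ} for the bulk of Wigner matrices and $\beta$-ensembles. Our statements are modeled on theirs. Their proofs rest on Hankel determinants, loop equations or Dyson Brownian motion.

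Several ingredients below have precedents. Scattering matrices of graphs with open leads are standard in quantum chaos \cite{KS}. The characteristic polynomial of a Haar unitary matrix was factorized by successive reduction of the dimension in \cite{BHNY}. Our exposure process is a discrete relative of the stochastic characteristic flow of \cite{vSW}; see \cite{HK} for a dynamical method for Erd\H os--R\'enyi graphs. Lemma \ref{l:smooth} is a form of Esseen's smoothing argument. The lower bound uses the multiscale second moment method \cite{Kistler}, with truncated exponential weights as in \cite{Ber}.

\subsection{Outline of the Paper}
Section \ref{s:pre} introduces the exposure process. Section \ref{s:main} states the main estimates and derives Theorems \ref{t:main} and \ref{t:count} from them. Sections \ref{s:one}, \ref{s:two} and \ref{s:three} prove these estimates by analyzing the three stages of the process.

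\subsection{Notation}
We set
\[
q=d-1,\qquad M=Nd,\qquad L=\log N,\qquad \eps=\frac1{\log L},\qquad\alpha=(\log\log L)^{-1/4}.
\]
Thus $1/\log(1/\eps)=\alpha^4$. Constants may depend on $d$, and $N$ is large. A statement holds \emph{with overwhelming probability} (w.o.p.) if for each $\mathfrak C$ it holds with probability at least $1-N^{-\mathfrak C}$, where the implicit constants in the statement may depend on $\mathfrak C$. For vectors $f$ on an index set of size $n$ we write $\av f=n^{-1}\sum_xf_x$. We write $\one$ for the all-ones vector and put $\Pi_n=\one\one^\top/n$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_\HS$.

\section{Preliminaries}\label{s:pre}

\subsection{Scattering Matrices}
Fix $\beta\ge1/2$ and put $\sigma=1/\beta$.

\begin{definition}
A complex symmetric $n\times n$ matrix $S$ is \emph{admissible} if $S\one=\one$ and
\[
Q=Q(S):=I+\beta\Im S-S^*S
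\]
is positive definite on $\one^\perp$. We write $D_x=S_{xx}$ and $w_x=\sum_y|S_{xy}|^2$.
\end{definition}

We have $Q\one=0$ and $Q=(1+\beta^2/4)I-(S-\ri\beta/2)^*(S-\ri\beta/2)$. Hence the admissible matrices form a convex set containing $\Pi_n$, and they satisfy
\begin{equation}\label{e:ward}
\|S\|\lesssim\beta,\qquad\|Q\|\lesssim\beta^2,\qquad w_x+Q_{xx}=1+\beta\Im D_x\le1+\beta|D_x|.
\end{equation}

Let $J$ be the permutation matrix of a perfect matching of the index set. If $Sv=Jv$, then $v^*Qv=0$. Thus $\det(I-JS)|_{\one^\perp}$ never vanishes on the admissible set. The \emph{phase} $\Theta(J,S)$ is its continuous argument, normalized by $\Theta(J,\Pi_n)=0$. On the segment between two admissible matrices $S,\tS$, this determinant is a polynomial of degree at most $\operatorname{rank}(S-\tS)$. Therefore
\begin{equation}\label{e:rank}
|\Theta(J,S)-\Theta(J,\tS)|\le\pi\operatorname{rank}(S-\tS).
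\end{equation}

For a pair $p=\{a,b\}$, let $o$ be the set of the other indices. Put
\[
\X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\chi=|S_{ab}|+|D_aD_b|.
\]
We call the pair \emph{regular} if $\chi\le1/8$.

\begin{lemma}[Gluing]\label{l:glue}
Let $S$ be admissible and $n\ge4$. Then $R=(\X-S_{pp})^{-1}$ exists, and $S'=S_{oo}+S_{op}RS_{po}$ is admissible. With $\Gamma=\binom I{RS_{po}}$,
\begin{equation}\label{e:transfer}
Q(S')=\Gamma^*Q(S)\Gamma,\qquad I-\tS'S'=\tilde\Gamma^\top(I-\tS S)\Gamma,
\end{equation}
where $\tS$ is any symmetric matrix for which $\tilde R$ exists. If $J=J'\oplus\X$, then $\Theta(J,S)=\theta_{ab}+\Theta(J',S')$, where $\theta_{ab}$ does not depend on $J'$. If the pair is regular and $n/\beta$ is large, then
\begin{gather}
R_{ab}=1+O(\chi),\qquad R_{aa}=D_b(1+O(\chi)),\qquad R_{bb}=D_a(1+O(\chi)),\label{e:R}\\
\theta_{ab}=-\Im\big(2S_{ab}+S_{ab}^2+D_aD_b\big)+O\big(|S_{ab}|^3+\chi|D_aD_b|\big).\label{e:theta}
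\end{gather}
\end{lemma}

\begin{proof}
If $v$ is supported on $p$ and $S_{pp}v=\X v$, then $v^*Qv=-\|S_{op}v\|^2\le0$. This forces $v=0$, so $R$ exists. We have $S\Gamma=\binom{S'}{\X RS_{po}}$. Since $\X$ is a real symmetric involution, \eqref{e:transfer} follows. From $S_{po}\one=(\X-S_{pp})\one$ we get $\Gamma\one=\one$. Hence $S'\one=\one$, and $S'$ is admissible.

For a symmetric matrix with zero row sums, the determinant on $\one^\perp$ is $n$ times any principal cofactor. We apply the Schur formula to the cofactor of $J-S$ at an index in $o$, and obtain
\[
\det(I-JS)|_{\one^\perp}=\frac n{n-2}\big((1-S_{ab})^2-D_aD_b\big)\det(I-J'S')|_{\one^\perp}.
\]
Since $\Pi_n'=\Pi_{n-2}$, the phases add, and $\theta_{ab}$ is the continuous argument of the middle factor. For a regular pair, $\chi\le1/4$ on the whole segment from $\Pi_n$ to $S$, so this argument is the principal one. This gives \eqref{e:theta}. Inverting the $2\times2$ matrix gives \eqref{e:R}.
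\end{proof}

Let $P$ be a real orthogonal projection onto a subspace of $\one^\perp$ of codimension at most two. The \emph{compression} of $S$ is $PSP+\Pi_n$. It is admissible, because its matrix $Q$ is block diagonal, dominates $PQ(S)P$ on the range of $P$, and is the identity on the rest of $\one^\perp$. By \eqref{e:rank}, a compression changes the phase by at most $4\pi$.

To \emph{erase} a set $p$ of one or two indices is to compress to the vectors in $\one^\perp$ that vanish on $p$. Let $e$ be the indicator of the other indices, $m=n-|p|$ and $v=S_{op}\one$. Then
\[
PSP=(S_{oo}\oplus0)+\frac{ve^\top+ev^\top-ee^\top}m-\frac{e^\top v}{m^2}ee^\top,\qquad \|v\|+|e^\top v|\lesssim\|S\|.
\]
Thus an erasure sets the rows and columns in $p$ to zero and adds a matrix $\mathcal E$ with
\begin{equation}\label{e:erase}
\operatorname{rank}\mathcal E\lesssim1,\qquad\|\mathcal E\|\lesssim\|S\|/\sqrt n,\qquad\sum_x|\mathcal E_{xx}|^2\lesssim\|S\|^2/n^2.
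\end{equation}
To \emph{discard} a pair is to erase it and then glue it. This gluing has $\theta_{ab}=0$. The result is $(PSP)_{oo}+\Pi_{n-2}=S_{oo}+\mathcal E$, with $\mathcal E$ again as in \eqref{e:erase}.

After padding with zeros, each of these operations changes $S$ by a matrix of bounded rank and of norm $O(\beta)$. So it changes $\sigma\tr S$ and $\sigma^2\tr Q$ by $O(1)$. The same holds for $\sigma^2\tr(\tS S)$ if $\|\tS\|\lesssim\beta$.

\subsection{The Phase of the Graph}
Attach $d$ half-edges to each vertex, and let $J$ be a uniform perfect matching of the $M$ half-edges. The resulting multigraph is simple with probability bounded away from zero, and it is uniform given that it is simple \cite{Bol}. We may therefore work with the multigraph.

Let $K_{xy}=1$ if $x\ne y$ are half-edges at the same vertex, and $K_{xy}=0$ otherwise. For $\zeta=re^{\ri\vartheta}$ with $0<r<1$ and $0<\vartheta<\pi$, put
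\begin{equation}\label{e:init}
u=\frac\zeta{\sqrt q},\qquad\beta=\frac{q-1}{\sqrt q\sin\vartheta},\qquad S_M=uK+(1-qu)\Pi_M.
\end{equation}
On $\one^\perp$ the matrix $S_M$ has eigenvalues $qu$ and $-u$. The corresponding eigenvalues of $Q(S_M)$ are $(1-r)(1+qr)$ and $(1-r)(1+r/q)$. So $S_M$ is admissible. We write $\Theta(\zeta)=\Theta(J,S_M)$.

\begin{lemma}\label{l:poisson}
Let $\omega_z$ be the harmonic measure on $\mathbb R$ seen from $z=\zeta+1/\zeta$. Then
\[
\Theta(\zeta)=-\int\cD\,\mathrm d\omega_z+O(1).
\]
\end{lemma}

\begin{proof}
The Ihara--Bass formula \cite{Bass} reads
\[
\det(I-uJK)=(1-u^2)^{M/2-N}\prod_{j=1}^N(1-\lambda_j\zeta+\zeta^2).
\]
Restricting to $\one^\perp$ removes the factor $1-qu$, whose argument is bounded. Next,
\[
\int\log(1-x\zeta+\zeta^2)\varrho_d(x)\,\mathrm dx=-(d/2-1)\log(1-u^2).
\]
To check this, differentiate in $\zeta$ and use $\int(z-x)^{-1}\varrho_d(x)\,\mathrm dx=\zeta/(1-u^2)$. Finally, for real $x$ the continuous argument of $1-x\zeta+\zeta^2=\zeta(z-x)$ is $\vartheta-\pi\omega_z((-\infty,x))$. Integrating this against $\sum_j\delta_{\lambda_j}-N\varrho_d$ proves the claim.
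\end{proof}

\subsection{Exposure and Tests}
We reveal $J$ in steps, labeled by the number $n=M,M-2,\dots$ of unmatched half-edges. At each step we choose an unmatched half-edge $a$ and reveal its partner $b$, which is uniform among the others. We then either \emph{accept} the pair and glue it, or discard it. Between steps we may apply compressions. At any time, with $J_n$ the remaining matching and $S$ the current matrix,
\begin{equation}\label{e:decomp}
\Theta(\zeta)=\sum_{\rm accepted}\theta_{ab}+\Theta(J_n,S)+O(\text{number of compressions and discards}).
\end{equation}

We write $\E_n$ for the expectation over $(a,b)$ given the past. For a function $F$ of $S$, we write $\Delta F$ for the change that gluing $(a,b)$ would cause, whether or not the pair is accepted. Except in Section \ref{s:three}, $a$ is uniform. In that case, for any matrix $B$ and nonnegative vectors $f,f'$,
\begin{equation}\label{e:mean}
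\E_nB_{ab}=\frac{\one^\top B\one-\tr B}{n(n-1)},\qquad\E_n|B_{ab}|^2\le\frac{2\|B\|_\HS^2}{n^2},\qquad\E_nf_af'_b\le2\av f\av{f'}.
\end{equation}

A \emph{test} is a real function $\xi$ of $(a,b)$, where the function is determined by the past. Its \emph{cost} is
\[
[\xi]=|\E_n\xi|+\E_n\min\{|\xi|,\xi^2\}.
\]
Note that $[\xi+\xi']\lesssim[\xi]+[\xi']$, that $[\xi]\le2\E_n|\xi|$, and that $[\xi]\le|\E_n\xi|+\E_n\xi^2$. We use a bounded number of sequences of tests, and we discard a pair exactly when some test has $|\xi|>1$. Error terms derived for regular pairs are set to zero on the other pairs.

\begin{lemma}\label{l:conc}
\begin{enumerate}
\item[(a)] Let $\xi_n$ be real and adapted, and let $s>0$ be deterministic with $s|\xi_n|\le1$. Then w.o.p., on every time interval,
\[
\Big|\sum(\xi_n-\E_n\xi_n)\Big|\le s\sum\E_n\xi_n^2+O(L/s).
\]
\item[(b)] Suppose that the total cost of all tests is always at most $\gamma L$, where $\gamma\le1/2$. Then w.o.p.\ the number of discards is $O(L/\log(1/\gamma))$. The same bound holds for the sum of each sequence of tests over the accepted steps of any time interval.
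\end{enumerate}
\end{lemma}

\begin{proof}
Both parts follow from Markov's inequality for an exponential supermartingale and a union bound over intervals. For (a), use $e^x\le1+x+x^2$ for $|x|\le1$. For (b), put $s=\frac12\log(1/\gamma)$, and let $\xi'$ be one of $\pm\xi\,1_{|\xi|\le1}$ and $1_{|\xi|>1}$. Since $e^{sx}\le1+sx+e^sx^2$ for $|x|\le1$, we have $\E_ne^{s\xi'}\le\exp(2e^s[\xi])$. Hence $\sum\xi'\le O(L/s)$ w.o.p. Removing the discarded steps changes such a sum by at most their number.
\end{proof}

\section{Main Estimates and Proofs of the Theorems}\label{s:main}

\subsection{Main Estimates}
For each index with $\hi\ge\sqrt\alpha L$, define $\zeta_i=re^{\ri\vartheta}$ by
\begin{equation}\label{e:zeta}
2\cos\vartheta=\gamma_i,\qquad1-r^2=\frac{\alpha L}{M\sigma^2},
\end{equation}
with $\sigma=1/\beta$ as in \eqref{e:init}. Then $\sigma\asymp\varrho_d(\gamma_i)$, $N\sigma^3\asymp\hi$ and $1-r\lesssim\sqrt\alpha\,\sigma$. Give the edges of $J$ a uniformly random order and orientation. The following two statements refer to the filtration that reveals them in this order.

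\begin{theorem}\label{t:mart}
For each such $i$ there are martingale differences $g_n=g_n^i$ with $|g_n|\le4\eps$ and $\E_ng_n^2\lesssim1/n$ such that w.o.p., uniformly in $i$,
\[
\Theta(\zeta_i)=\sum_ng_n+o(L),\qquad\sum_n\E_ng_n^2\le\log\hi+o(L).
\]
\end{theorem}

\begin{proposition}\label{p:cov}
Fix $\eta>0$. There is $c>0$ such that w.o.p., for all $i,i'\in[\eta N,(1-\eta)N]$ and $N^\eta\le n\le N^{1-\eta}$,
\[
\E_n(g_n^i)^2=\frac{2+o(1)}n,\qquad\E_n|g_n^i|^3\le\frac{N^{-c}}n,\qquad|\E_ng_n^ig_n^{i'}|\lesssim\frac1{L^2n}\quad\text{if }|i-i'|\ge L^3n.
\]
\end{proposition}

\subsection{Upper Bounds}

\begin{lemma}\label{l:smooth}
For every $E\in\mathbb R$ there is an index $i$ with $\hi\ge\sqrt\alpha L$ and $|i-N\int_E^\infty\varrho_d|\le L$ such that
\[
|\cD(E)|\le|\Theta(\zeta_i)|+C\sqrt\alpha\,(L+\|\cD\|).
\]
\end{lemma}

\begin{proof}
Let $k=\lceil\sqrt\alpha L\rceil$ and $j=\lceil N\int_E^\infty\varrho_d\rceil$. We may assume $|\cD(E)|\ge20k$. Suppose $\cD(E)>0$. Then $N-j\ge6k$, and we take $i=j+2k$. By monotonicity of the counting function, $\cD\ge\cD(E)-Ck$ on $[\gamma_{i+k},\gamma_{i-k}]$. The point $z=\zeta_i+1/\zeta_i$ satisfies $|z-\gamma_i|\lesssim\alpha L/(N\sigma)$, whereas $|\gamma_{i\pm k}-\gamma_i|\asymp k/(N\sigma)$. So this interval has $\omega_z$-measure $1-O(\sqrt\alpha)$, and Lemma \ref{l:poisson} gives the claim. If $\cD(E)<0$, argue in the same way with $i=j-2k$.
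\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}(i) and of \eqref{e:profile}]
Freedman's inequality \cite{Freedman} gives
\[
\P\Big(\Big|\sum g_n\Big|\ge y,\ \sum\E_ng_n^2\le v\Big)\le2\exp\Big(-\frac{y^2}{2v+8\eps y}\Big).
\]
By Theorem \ref{t:mart}, for fixed $x,\eta>0$,
\begin{equation}\label{e:tails}
\P(|\Theta(\zeta_i)|>xL)\le N^{-x^2/2+o(1)},\qquad\P\big(|\Theta(\zeta_i)|>\sqrt2\log\hi+\eta L\big)\le\hi^{-1}N^{-\eta/2}.
\end{equation}
Lemma \ref{l:smooth} gives $\|\cD\|\le(1+o(1))\max_i|\Theta(\zeta_i)|+o(L)$. A union bound now proves the tail estimate for $\|\cD\|$. By the definition of $\cD$,
\begin{equation}\label{e:convert}
\cD(\lambda_i)\le\pi N\int_{\gamma_i}^{\lambda_i}\varrho_d\le\cD(\lambda_i-).
\end{equation}
If $\hi\ge C\|\cD\|$, then $\varrho_d\asymp\varrho_d(\gamma_i)$ between $\gamma_i$ and $\lambda_i$. This gives the rest of (i).

For \eqref{e:profile}, we may assume $\|\cD\|\le2L$. Sum the second bound in \eqref{e:tails} over $i$, and use Lemma \ref{l:smooth} and \eqref{e:convert}. With probability $1-o(1)$, for all $i$,
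\[
\pi N\Big|\int_{\gamma_i}^{\lambda_i}\varrho_d\Big|\le\sqrt2\log\hi+2\eta L.
\]
If $\hi\ge L^2$, the left side is $(1+o(1))\pi N\varrho_d(\gamma_i)|\lambda_i-\gamma_i|$. If $\hi<L^2$, the right side is at most $3\eta L$. In that case let $\lambda_i^*$ be the point of $[-2,2]$ closest to $\lambda_i$. Since $\varrho_d$ is comparable to a concave function on $[-2,2]$, we get $N\varrho_d(\gamma_i)|\lambda_i^*-\gamma_i|\lesssim\eta L$. For $i\ge2$, \eqref{e:tight} bounds $N\varrho_d(\gamma_i)|\lambda_i-\lambda_i^*|$ by $L^{2/3}$ times a tight random variable. Since $\eta$ is arbitrary, \eqref{e:profile} follows.
\end{proof}

\subsection{Lower Bounds}

\begin{proof}[Proof of Theorem \ref{t:count}(ii) and of \eqref{e:LLN}]
Let $\mathcal I$ be the set of $i$ with $\gamma_i$ in the middle third of $I$. Fix a large integer $m$, and fix $s,\eta>0$ with $\rho:=s^2/2+2\eta<1$. For $2\le j\le m-1$ define the block
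\[
B_j=\{n:N^{1-j/m}<n\le N^{1-(j-1)/m}\}.
\]
The steps outside these blocks have total variance $O(L/m)$. By Freedman's inequality, with probability $1-o(1)$ they contribute $O(L/\sqrt m)$ to $\sum g_n^i$ for all $i\in\mathcal I$.

Let $\Omega$ be the event of Proposition \ref{p:cov} for these indices and blocks. Put
\[
\mathcal M_i=\prod_j\prod_{n\in B_j}\frac{e^{sg_n^i}}{\E_ne^{sg_n^i}},\qquad A_i=\Omega\cap\bigcap_j\Big\{\Big|\sum_{n\in B_j}g_n^i-\frac{sL}m\Big|\le\frac{\eta L}m\Big\},\qquad\mathcal Z=\frac1{|\mathcal I|}\sum_{i\in\mathcal I}\mathcal M_i1_{A_i}.
\]
We have $\E\mathcal M_i=1$, and $\E\mathcal M_i^2\le N^C$ because $\E_n(g^i_n)^2\lesssim1/n$. So $\Omega$ has probability $1-o(1)$ under the tilted law $\mathcal M_i\,\mathrm d\P$. Under this law $g_n^i$ has conditional variance $O(1/n)$, and on $\Omega$ its conditional mean is $(2s+o(1))/n$. Since $n$ runs over even integers, $\sum_{B_j}2/n=L/m+o(1)$. Chebyshev's inequality gives $\E\mathcal Z=1-o(1)$.

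For $i,i'\in\mathcal I$, let $k$ be the smallest element of $\{1,\dots,m-1\}$ with $|i-i'|\ge L^3N^{1-k/m}$. Put $k=m-1$ if there is none. On $A_{i'}$, each block contributes at most $N^{\rho/m}$ to $\mathcal M_{i'}$. On $\Omega$, Taylor expansion gives
\[
\prod_{j>k}\prod_{n\in B_j}\frac{\E_ne^{s(g_n^i+g_n^{i'})}}{\E_ne^{sg_n^i}\,\E_ne^{sg_n^{i'}}}=1+o(1).
\]
Thus $\mathcal M_i\mathcal M_{i'}1_{A_i\cap A_{i'}}$ is at most $(1+o(1))N^{\rho(k-1)/m}$ times an exponential martingale of mean one. This martingale uses $g^i$ on the blocks $j\le k$ and $g^i+g^{i'}$ on the others. The fraction of pairs with a given $k\ge2$ is $O(L^3N^{-(k-1)/m})$. Hence $\E\mathcal Z^2\le1+o(1)$, and $\P(\mathcal Z>0)\to1$.

Therefore, with probability $1-o(1)$,
\[
\max_{i\in\mathcal I}\Theta(\zeta_i)\ge(s-\eta)(1-2/m)L-CL/\sqrt m.
\]
The same argument applies to $-\Theta$. We let $m\to\infty$, $\eta\to0$ and $s\to\sqrt2$. In Lemma \ref{l:poisson} we have $\omega_z(I)=1-o(1)$, so (ii) follows with the help of (i).

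Finally, let $E$ lie in a fixed compact subset of $(-2,2)$, and put $i=\#\{j:\lambda_j>E\}$. Then $\pi N\int_{\gamma_i}^{\lambda_i}\varrho_d\ge\cD(E)-\pi/2$. So (ii) gives the lower bound in \eqref{e:LLN}. The upper bound follows from \eqref{e:profile}.
\end{proof}

\section{The First Stage}\label{s:one}

From now on we fix $\zeta=\zeta_i$, start from $S_M$, and write $\nu=\sigma^2n$. Initially $\nu\gtrsim N^{1/3}$. The first stage consists of the steps with $\nu>L/\eps$. Put
\[
\delta=\eps^{10},\qquad\delta_n=\min\{L,\delta\nu^\eps\},\qquad\hb=\beta(1+\delta_n)^2,\qquad\mu=\mu_n=\hb\sqrt{L/n}.
\]
We have $\delta_n\asymp\delta$ when $\nu$ is at most a fixed power of $L$. Also $\mu_nn^{1/4}$ is decreasing in $n$. Summing over the first stage, for fixed $c>0$,
\begin{equation}\label{e:sums}
\sum\frac{\mu^c}n\lesssim\eps^{c/2},\qquad\sum\frac1{n\delta_n^2}\lesssim\eps^{-21}.
\end{equation}

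Fix a smooth radial function $\psi$ on $\mathbb C$, nondecreasing in the radius, with $\psi(u)=|u|^4$ for $|u|\le2$ and $\psi$ constant for $|u|\ge3$. We monitor
\[
\hD_x=\frac{D_x}{\delta_n},\qquad U=\sum_x|\hD_x|^2,\qquad\psi_x=\sum_y\psi(S_{xy}),\qquad\bar\psi=\frac1n\sum_x\psi_x,\qquad t=\sigma\tr S.
\]
Before each step we \emph{clean}: as long as some $x$ has $|\hD_x|>1$, we erase one such $x$. We write $U_k$ and $\bar\psi_k$ for the values when step $k$ is taken.

Let $\nu_*=L^{C_*}$, where the constant $C_*\ge20$ is fixed in Lemma \ref{l:two}. We halt the process as soon as an erasure or a step produces a state that violates one of the following conditions.
\begin{enumerate}
\item[(A1)] $\bar\psi+\frac12\sum_{k>n}\bar\psi_k/k\le3/4$.
\item[(A2)] $U\le L$ and $\sum_{k>n}U_k/k\le\eps^{-1/2}L$. There have been at most $L$ erasures, counting discards.
\item[(A3)] $|t|\le L^5$. If $\nu\le\nu_*$, then $|t|\le\eps^{-1/3}\delta L$.
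\end{enumerate}
The lemmas below concern the halted process, including its final state. They show that w.o.p.\ this state still satisfies (A1)--(A3), so that no halt occurs.

When a step is taken, \eqref{e:ward} gives
\begin{equation}\label{e:basic}
\begin{gathered}
\beta\av{|D|^2}^{1/2}\le\mu\lesssim\sqrt\eps,\qquad\max_xw_x\lesssim\beta(1+\delta_n),\qquad\av{w^2}\lesssim1,\qquad\av{w1_{w>2}}\lesssim\mu,\\
\E_n|S_{ab}|^2\lesssim\frac1n,\qquad\E_n|D_aD_b|^2\lesssim\frac{\mu^2L}n,\qquad\E_n\min\{|S_{ab}|^2,|S_{ab}|^4\}\lesssim\frac{\bar\psi+\mu}n.
\end{gathered}
\end{equation}
In particular $\E_n\chi^2\lesssim L/n$.

We always use the test $2\cdot1_{\chi>1/8}$, so accepted pairs are regular. Its cost is $O((\bar\psi+\mu L)/n)$. The other tests are named in Lemmas \ref{l:U}, \ref{l:t}, \ref{l:phase} and \ref{l:Q}. For each of them, (A1)--(A3) alone bound the total cost by $O(\eps^{1/6}L)$. Thus Lemma \ref{l:conc}(b) applies, with the bound $O(\alpha^4L)$.

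\subsection{Delocalization of the Rows}

\begin{lemma}\label{l:psi}
W.o.p., (A1) holds throughout, and $\bar\psi_n\lesssim(n/M)^c+\sqrt{\mu_n}$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\Xi=\sum_x\psi_x$. Write the derivative of $\psi$ at $S_{xy}$ as $v\mapsto\Re(F_{xy}v)$, and put $B=SFS$. We claim that for regular pairs
\begin{equation}\label{e:Xi}
\Delta\Xi\le-2\psi_a-2\psi_b+2\psi_a\psi_b+2\Re B_{ab}+\mathcal R,\qquad\mathcal R\ge0,\quad\E_n\mathcal R\lesssim\sqrt\mu.
\end{equation}
Deleting the rows and columns in $p$ contributes $-2\psi_a-2\psi_b+O(\|S_{pp}\|^2)$, and $\E_n\|S_{pp}\|^2\lesssim\mu^2$. With $H=S_{op}RS_{po}$, Taylor's formula bounds the remaining change by
\begin{equation}\label{e:three}
\Re\sum_{x,y\in o}F_{xy}H_{xy}+\sum_{x,y\in o}\psi(H_{xy})+C\sum_{x,y\in o}\min\{1,|S_{xy}|\}|H_{xy}|^2.
\end{equation}

We have $|F_{xy}|\lesssim\min\{|S_{xy}|,|S_{xy}|^2\}$, so $\|F\|\lesssim\max_xw_x$ by the Schur test. By \eqref{e:R}, the first term in \eqref{e:three} equals
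\[
2\Re B_{ab}+O\big(\chi|B_{ab}|+\|S_{pp}\|(w_a+w_b)+\|F\|(w_a|D_b|+w_b|D_a|)\big).
\]
Since $\|B\|_\HS\lesssim\hb^2\sqrt n$, the error has mean $O(\mu)$ by \eqref{e:basic}.

Write $H=H^0+H^1$ with $H^0_{xy}=S_{xa}S_{yb}+S_{xb}S_{ya}$. Then
\[
\|H^1\|_\HS\lesssim\chi\sqrt{w_aw_b}+w_a|D_b|+w_b|D_a|,
\]
whose square has mean $O(\mu)$ on regular pairs. So we may replace $H$ by $H^0$ in the last two terms of \eqref{e:three}, with an error of mean $O(\sqrt\mu)$. The third term then has mean at most $Cn^{-2}\sum_{x,y}|S_{xy}|w_xw_y\lesssim n^{-1/2}$.

For the second term, put
\begin{equation}\label{e:G}
G=\sum_x|S_{xa}S_{xb}|^2,\qquad\text{so that}\quad\E_nG\lesssim\av{w^2}/n\lesssim1/n.
\end{equation}
Using $|\psi(u+v)-\psi(u)-\psi(v)|\lesssim|uv|\min\{1,|u|+|v|\}$ and Cauchy--Schwarz, we get
\[
\sum\psi(H^0_{xy})\le2\sum\psi(S_{xa}S_{yb})+C\min\{w_aw_b,\sqrt{w_aw_b}\,G\}.
\]
The minimum is at most $(w_aw_b)^{3/4}G^{1/2}$, which has mean $O(n^{-1/2})$. The sum $\sum\psi(S_{xa}S_{yb})$ is at most $\psi_a\psi_b$ if $w_a,w_b\le2$, and it is always $O(w_aw_b)$. Together with \eqref{e:basic}, this proves \eqref{e:Xi}.

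Since $H=S'-S_{oo}$ has rank at most two and norm $O(\beta)$, we have $|\Delta\Xi|\lesssim\hb^2$. The explicit terms in \eqref{e:Xi} are also $O(\hb^2)$, so we may assume $\mathcal R\lesssim\hb^2$. The right side of \eqref{e:Xi} then has second moment $O(\hb^2)$. Since $S\one=\one$, \eqref{e:mean} gives $|\E_nB_{ab}|\lesssim\hb/n$.

Now $\Delta\bar\psi=(\Delta\Xi+2\bar\psi)/(n-2)$ and $\bar\psi\le3/4$. So $\Delta\bar\psi$ is bounded above by a variable of size $O(\mu^2/L)$, with second moment $O(\mu^2/(Ln))$ and mean at most $(-\bar\psi/2+C\sqrt\mu)/n$. By \eqref{e:erase}, an erasure or a discard raises $\bar\psi$ by $O(\mu^2/L)$. Apply Lemma \ref{l:conc}(a) with $s=L/\mu_n$ to the steps before time $n$. For all $n'>n$,
\[
\bar\psi_n+\frac12\sum_{n<k\le n'}\frac{\bar\psi_k}k\le\bar\psi_{n'}+C\sqrt{\mu_n}.
\]
Since $\bar\psi_M\le1/q+o(1)\le1/2+o(1)$, this proves (A1). It also shows that $\bar\psi_k\ge\bar\psi_n-C\sqrt{\mu_n}$ for $k>n$. Inserting this into the sum gives $\bar\psi_n\le\frac12\bar\psi_{100n}+C\sqrt{\mu_n}$ whenever $100n\le M$. Iteration proves the decay.
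\end{proof}

\subsection{The Diagonal}

\begin{lemma}\label{l:U}
W.o.p., (A2) holds throughout, and the sum of $|\hD_x|^2$ over all cleaning erasures is $O(\alpha^4L)$.
\end{lemma}

\begin{proof}
We first keep $\delta_n$ fixed during the step. Gluing adds to $\hD_x$ the amount
\[
h_x=\delta_n^{-1}\big(R_{aa}S_{xa}^2+R_{bb}S_{xb}^2+2R_{ab}S_{xa}S_{xb}\big).
\]
For a regular pair, this formula gives $|h_a|\lesssim\chi|\hD_a|$ and $|h_b|\lesssim\chi|\hD_b|$. With $B=S\diag(\overline{\hD})S$, it follows that
\begin{equation}\label{e:dU}
\Delta U\le-(1-C\chi)\big(|\hD_a|^2+|\hD_b|^2\big)+2\delta_n^{-1}\Re\tr(RB_{pp})+\sum_x|h_x|^2.
\end{equation}

\emph{The linear term.} Put $m_y=\sum_x|\hD_x||S_{xy}|^2$, so that $|B_{yy}|\le m_y$. The Schur test gives $\sum_ym_y^2\lesssim\hb^2L$. By Cauchy--Schwarz, $|\tr B|+|\one^\top B\one|\lesssim\sqrt{nL}$. To bound $\|B\|_\HS$, we split $\hD$ according to whether $w_x\le2$. The first part contributes $O(\beta\sqrt L)$. On the second part $w_x\le2\beta|D_x|$, so it contributes at most $\sum_{w_x>2}|\hD_x|w_x\le2\beta\delta_nL$.

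By \eqref{e:mean}, each of $\hD_bB_{aa}$, $\hD_aB_{bb}$ and $B_{ab}/\delta_n$ therefore has second moment $O(\mu^2L/n)$ and mean $O(\mu(L+|t|/\delta_n)/n)$. The factors $1+O(\chi)$ in \eqref{e:R} add an error of mean $O(\mu L/n)$.

\emph{The quadratic term.} Let $k_a=\sum_x|S_{xa}|^4$, and let $G$ be as in \eqref{e:G}. Then
\[
\sum_x|h_x|^2\le(1+\eps)(1+C\chi)\big(k_a|\hD_b|^2+k_b|\hD_a|^2\big)+C\big(|\hD_a\hD_b|+\eps^{-1}\delta_n^{-2}\big)G.
\]
Here $\E_n|\hD_a\hD_b|G\lesssim n^{-2}\sum_ym_y^2\lesssim\mu^2/n$. Also $k_a\le w_a^2\le(1+\hb|\hD_a|)^2$ and $|D_aD_b|\lesssim\hb|\hD_a|$. Given $b$, the mean of $|S_{ab}|$ is $O(\sqrt{\hb/n})$. Thus
\[
\E_n\big(\chi+(k_a-1)_+\big)|\hD_b|^2\lesssim\mu L/n.
\]

Inserting these bounds in \eqref{e:dU}, we obtain for regular pairs
\[
\Delta U\le-\mathcal X+\xi,\qquad\mathcal X=(1-k_a)_+|\hD_b|^2,\qquad[\xi]\lesssim\frac1n\Big(\eps U+\frac1{\eps\delta_n^2}+\mu L+\frac{\mu|t|}{\delta_n}\Big).
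\]
We use $\xi$ as a test. Its total cost is $O(\eps^{1/6}L)$ by (A2), (A3) and \eqref{e:sums}.

Replacing $\delta_n$ by $\delta_{n-2}$ multiplies $U$ by $1+O(\eps/n)$. In total this adds $O(\sqrt\eps L)$, plus an $o(1)$ fraction of what is later removed by cleaning. By \eqref{e:erase}, a discard raises $U$ by $o(1)$. A cleaning erasure lowers $U$ by at least $|\hD_x|^2-o(1)\ge|\hD_x|^2/2$; in particular, cleaning terminates. Initially $U=o(1)$. So at all times,
\[
U+\sum_{\rm steps}\mathcal X+\sum_{\rm cleanings}|\hD_x|^2=O(\alpha^4L).
\]
The discarded steps may be included here because $0\le\mathcal X\le1$.

Finally, $k_a=\psi_a$ whenever $\psi_a<1$. So (A1) gives $\E_n\mathcal X\ge U/(5n)$. Lemma \ref{l:conc}(a) with $s=1/2$ now yields $\sum_kU_k/k=O(L)$.
\end{proof}

\subsection{The Two-Point Function}
Let $\tS=S$. If $\sigma\asymp1$, we also allow $\tS$ to be the process of any index with $\tilde\sigma\asymp1$, driven by the same pairs, or the complex conjugate of that process. We stop when either process halts. Let $\tilde\zeta$ be the parameter of $\tS$, conjugated in the last case. Put
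\[
W=I-\tS S,\qquad\z=\sigma^2\tr W,\qquad\kappa=\z/\nu=n^{-1}\tr W.
\]
Then $|\kappa|\lesssim1$, and the initial value is
\begin{equation}\label{e:zM}
\z_M=\sigma^2M(1-\zeta\tilde\zeta)+O(1).
\end{equation}

\begin{lemma}\label{l:two}
If $C_*$ is large enough, then w.o.p., for all $\nu\ge\nu_*$,
\[
|\z|\lesssim|\z_M|+\nu_*,\qquad\text{and}\qquad|\kappa-1|\lesssim L^{-2}\quad\text{if }\nu\le|\z_M|/L^2.
\]
\end{lemma}

\begin{proof}
Here $\prec$ hides a factor $L^C$. We use only (A2) and $|t|\le L^5$, so $C$ does not depend on $C_*$. By \eqref{e:transfer},
\[
\Delta\tr W=-\tr W_{pp}+\tr(RS_{po}W_{op})+\tr(\tilde RW_{po}\tS_{op})+\tr(\tilde RW_{pp}RS_{po}\tS_{op}).
\]
We substitute $S_{po}W_{op}=(SW)_{pp}-S_{pp}W_{pp}$, and likewise in the other two products.

The matrices $S$, $\tS$, $\sigma W$, $\sigma S\tS$, $\sigma^2SW$ and $\sigma^2W\tS$ have entries $\prec1$ and Hilbert--Schmidt norms $O(\sqrt n)$. Call their $(a,b)$ and $(b,a)$ entries \emph{small}, and also the variables $D_a,D_b,\tilde D_a,\tilde D_b$. Each small variable has second moment $\prec1/n$. Expand $\Delta\z$ to first order in the small variables. Since $|\Delta\z|\lesssim1$ for every pair, the remainder is $\prec$ the sum of their squared moduli, whether or not the pair is regular.

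The term of order zero is $-2\sigma^2W_{aa}W_{bb}$. Up to symmetry, the terms of order one are
\[
\sigma^2(SW)_{ab},\qquad\sigma^2D_b(SW)_{aa},\qquad\sigma^2S_{ab}f_af'_b,
\]
where each of $f,f'$ is $\one$ or the diagonal of $W$. By \eqref{e:mean}, they have means $\prec1/n$. For the first we use $W\one=0$, for the second $|t|\prec1$, and for the third $\|S\|\lesssim\beta$.

Moreover $|1-W_{xx}|^2\le w_x\tilde w_x$, so $\av{|W_{xx}|^2}\le2\Re\kappa+O(\mu+\tilde\mu)$. Altogether,
\[
\Big|\E_n\Delta\z+\frac{2\z^2}{(n-2)\nu}\Big|\prec\frac1n,\qquad\E_n|\Delta\z|^2\prec\frac{1+|\z|}n.
\]
Since $\Delta(1/\nu)=2/((n-2)\nu)$, the quantity $\Upsilon=1/\z-1/\nu$ is almost conserved. Precisely, fix $m\ge\nu_*/4$. While $|\z|\ge m$, we have
\[
|\Delta\Upsilon|\lesssim m^{-2},\qquad|\E_n\Delta\Upsilon|\prec m^{-2}/n,\qquad\E_n|\Delta\Upsilon|^2\prec m^{-3}/n,
\]
and an erasure changes $\Upsilon$ by $O(m^{-2})$. Apply Lemma \ref{l:conc}(a) with $s=m^{3/2}$ to the real and imaginary parts. On any interval during which $|\z|\ge m$, the change of $\Upsilon$ is $\prec m^{-3/2}$. This is at most $1/(L^2m)$ if $C_*$ is large.

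For the first claim take $m=|\z_M|+\nu_*$. While $\nu\ge4m$, an excursion of $|\z|$ above $m$ cannot reach $2m$. For $\nu<4m$ we use $|\z|\lesssim\nu$.

For the second claim, fix the final value of $\nu$ and take $m=\nu/4$. Initially $|\Upsilon|\lesssim1/|\z_M|\le1/(L^2\nu)$. As long as $|\z|\ge m$, we therefore have $|1/\z|\le(1+o(1))/\nu$. So $|\z|$ never drops below $m$, and at the final time $|\Upsilon|\lesssim1/(L^2\nu)$.
\end{proof}

\subsection{The Trace}
From here on $\tS=S$ unless stated otherwise, so $|\z_M|\asymp\hi$. By \eqref{e:ward}, $|\kappa-1|\le\av w\le1+|t|/\nu$. The identity $W=Q-\beta\Im S-2\ri(\Im S)S$ gives
\begin{equation}\label{e:ImS}
\tr Q+2\|\Im S\|_\HS^2=n\Big(\Re\kappa+\frac{\Im t}\nu\Big),\qquad v:=\frac{\sigma^2\|W\|_\HS^2}n\lesssim|\kappa|+\frac{|t|}\nu.
\end{equation}

\begin{lemma}\label{l:t}
W.o.p., (A3) holds throughout.
\end{lemma}

\begin{proof}
We have $S_{po}S_{op}=I-S_{pp}^2-W_{pp}$ and $\tr R(I-S_{pp}^2)=\tr S_{pp}$. Hence $\Delta t=-\sigma\tr(RW_{pp})$. For regular pairs we write this as $\xi_1+\xi_2$, with
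\[
\xi_1=-\sigma(R_{aa}W_{aa}+R_{bb}W_{bb}),\qquad\xi_2=-2\sigma R_{ab}W_{ab}.
\]
For other pairs we put $\xi_1=\xi_2=0$. Using $|W_{xx}|\le2+\beta|D_x|$, $W\one=0$, \eqref{e:R} and \eqref{e:basic}, we find
\begin{align*}
|\xi_1|&\lesssim\min\{1,\delta_n\},&\E_n|\xi_1|^2&\lesssim\frac{\sigma^2\delta_n^2U}n,&\Big|\E_n\xi_1+\frac{2\kappa t}{n-1}\Big|&\lesssim\frac\sigma n\big(1+\delta_n\sqrt L+\delta_n\mu L\big),\\
|\xi_2|&\lesssim1,&\E_n|\xi_2|^2&\lesssim\frac vn,&|\E_n\xi_2|&\lesssim\frac{\sigma+\sqrt{vL}}n.
\end{align*}
Let $f=(|t|^2+\delta^2L^2)^{1/2}$. By concavity of the square root, for regular pairs
\[
\Delta f\le\eta_1+\eta_2,\qquad\eta_j=\frac{\Re(\bar t\xi_j)+|\xi_j|^2}f,\qquad|\eta_j|\le2|\xi_j|.
\]
By \eqref{e:erase}, erasing a set $p$ changes $f$ by at most $\sigma\sum_{x\in p}|D_x|+O(n^{-1/2})$.

\emph{A crude bound.} Recall that $\Re\kappa\ge-|t|/\nu$. For $\nu\ge\nu_*$, the variable $\eta_1+\eta_2$ has mean at most $L^{5/2}/n$ and second moment $O(L^3/n)$. Lemma \ref{l:conc}(a) with $s=1/L$ gives $f\le L^4$ in this range.

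\emph{The range $\nu\le\nu_*^3$.} Here $\delta_n\asymp\delta$ and $\sum1/n\lesssim\log L$. We use $\eta_2/\delta$ as a test, with total cost $O(\delta^{-2}\sqrt L\log L)$. To $\eta_1$ we apply Lemma \ref{l:conc}(a) with $s=\eps^{1/4}/\delta$, using (A2). By Lemma \ref{l:U}, cleanings and discards contribute $O(\delta L)$. Thus for $n'>n$ in this range,
\begin{equation}\label{e:f}
f_n-f_{n'}\le-\sum_{n<k\le n'}\frac{2\Re\kappa_k}{k-1}\,\frac{|t_k|^2}{f_k}+O(\eps^{-1/4}\delta L).
\end{equation}
By (A3), the first term on the right is at most $C\sum|t|^2/(n\nu)\lesssim\delta L$. So it suffices to show that $f\lesssim\eps^{-1/4}\delta L$ at some time with $\nu_*\le\nu\le\nu_*^3$. There are two cases.

Suppose $|\z_M|\ge L^2\nu_*^2$. By Lemma \ref{l:two}, $\kappa=1+o(1)$ for $\nu_*\le\nu\le\nu_*^2$. There the summand in \eqref{e:f} is at least $(f_k-\delta L)/k$. Let $f_n^*=L^5\prod(1-1/k)$, with the product over the steps $k>n$ of this range. Apply \eqref{e:f} from the last time at which $f\le\delta L+f^*$. This gives $f\le f^*+O(\eps^{-1/4}\delta L)$. At the end of the range $f^*\lesssim L^5\nu_*^{-1/2}\le1$.

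Suppose $|\z_M|<L^2\nu_*^2$. Then $\sigma\le N^{-1/4}$, so each erasure changes $f$ by at most $N^{-1/5}$. At steps with $\nu>\nu_*^3$ we use $(\eta_1+\eta_2)/\delta$ as a test, provided that its cost is at most $1/(nL)$. By Lemma \ref{l:two} and \eqref{e:ImS}, w.o.p.\ $|\kappa|+v\lesssim L^{-18}$ at all these steps, and then the proviso holds. Therefore $f\lesssim\delta L$ when $\nu$ reaches $\nu_*^3$.
\end{proof}

\subsection{The Martingale}
We have shown that w.o.p.\ the first stage runs to its end. Define
\[
g_n=-2(1-\E_n)\big(\Im S_{ab}\,1_{|S_{ab}|\le\eps}\big)
\]
at the steps of the first stage, and $g_n=0$ after it ends or halts.

\begin{lemma}\label{l:phase}
W.o.p., the sum of $\theta_{ab}$ over the accepted steps of the first stage is $\sum g_n+O(\alpha^4L)$, and $\sum\E_ng_n^2\le\log\hi+O(\log L)$.
\end{lemma}

\begin{proof}
We use the test $\xi=\theta_{ab}1_{\chi\le1/8}-g_n-\Im\kappa/(n-1)$. By \eqref{e:theta}, for every pair,
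\begin{align*}
\theta_{ab}1_{\chi\le1/8}={}&-2\Im S_{ab}1_{|S_{ab}|\le\eps}-\Im(S_{ab}^2+D_aD_b)\\
&+O\big(\eps|S_{ab}|^2+\eps^{-3}\min\{|S_{ab}|^2,|S_{ab}|^4\}+\chi|D_aD_b|\big).
\end{align*}
By \eqref{e:mean},
\[
|\E_n\Im S_{ab}|\lesssim\frac\mu n,\qquad-\E_n\Im S_{ab}^2=\frac{\Im\kappa+O(\mu)}{n-1},\qquad|\E_nD_aD_b|\lesssim\frac{|t|^2/\nu+\mu}n.
\]
With \eqref{e:basic}, this gives $n[\xi]\lesssim\eps+\eps^{-3}\bar\psi+\mu L+|t|^2/\nu$. The total cost is $O(\sqrt\eps L)$.

By Lemma \ref{l:two}, $\kappa=1+O(L^{-2})$ for $\nu_*\le\nu\le|\z_M|/L^2$. It also gives $|\kappa|\lesssim(|\z_M|+\nu_*)/\nu$, which we use for $\nu\ge|\z_M|+\nu_*$. The remaining steps have $\sum1/n=O(\log L)$. Hence $\sum|\Im\kappa|/n=O(\log L)$, which proves the first claim. By \eqref{e:ImS}, $\E_ng_n^2\le2(\Re\kappa+\mu)/(n-1)$. Summing over even $n$ proves the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cov}]
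Here $\beta\asymp1$, so the entries of $S$ are bounded. Lemma \ref{l:psi} and \eqref{e:basic} give $\E_n|S_{ab}|^4\le N^{-c}/n$. After decreasing $c$, this bounds the third moment. It also makes the truncation and the centering in $g_n$ negligible. If $\tS$ is the process of $i'$, then
\[
\E_ng_n^ig_n^{i'}=\frac2{n(n-1)}\Re\big(\tr\tS^*S-\tr\tS S\big)+O(N^{-c}/n).
\]
We apply Lemma \ref{l:two} and \eqref{e:zM} to both traces. Since $|1-\zeta_i\zeta_{i'}|\asymp1$, we have $\tr\tS S=O(n/L^2)$. Since $|1-\zeta_i\bar\zeta_{i'}|\gtrsim|i-i'|/N$, we have $\tr\tS^*S=O(n/L^2)$ when $|i-i'|\ge L^3n$. When $i=i'$, the conjugate pair has $\z_M=\alpha L+O(1)$, and so $\tr S^*S=n+O(\nu_*)$.
\end{proof}

\section{The Second Stage}\label{s:two}

The second stage runs from $\nu=L/\eps$ down to
\[
\nu_2=\eps^3L\quad\text{if }\sigma\ge\eps,\qquad\qquad\nu_2=\alpha^2L\quad\text{if }\sigma<\eps.
\]
The pairs remain uniform, irregular pairs are still discarded, and there is no cleaning. Put
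\[
h=\eps^{10}\sigma,\qquad\phi_x=(h^2+|D_x|^2)^{1/2},\qquad\Phi=\sum_x\phi_x,\qquad V=\diag(\bar D_x/\phi_x).
\]
By \eqref{e:ward}, $w_x\le2\phi_x/h$.

The function $\phi(u)=(h^2+|u|^2)^{1/2}$ is $1$-Lipschitz, and $\phi(u+v)\le\phi(u)+(\Re(\bar uv)+|v|^2/2)/\phi(u)$. We apply the second bound to the part $2S_{xa}S_{xb}$ of $\Delta D_x$, and the Lipschitz bound to the rest. For regular pairs this gives
\begin{equation}\label{e:Phi}
\begin{split}
\Delta\Phi\le{}&-\phi_a-\phi_b+(1+C\chi)(w_a|D_b|+w_b|D_a|)+2\Re(SVS)_{ab}\\
&+C\chi\sqrt{w_aw_b}+2|S_{ab}|(|D_a|+|D_b|)+2\sum_x\frac{|S_{xa}S_{xb}|^2}{\phi_x}.
\end{split}
\end{equation}

\begin{lemma}\label{l:second}
W.o.p., $\sigma\Phi\le\eps^8L$ throughout the second stage, and this stage contributes $O(\alpha^4L)$ to \eqref{e:decomp}.
\end{lemma}

\begin{proof}
At the start, (A2) gives $\sigma\Phi\le\eps^{10}\nu+\delta_n\sqrt{\nu L}\lesssim\eps^9L$. We halt if $\sigma\Phi>\eps^8L$. Before that, $\av w\le1+\sigma\Phi/\nu\le2$ and $\E_n|D_aD_b|\lesssim\eps^{16}L^2/(n\nu)$.

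The key cancellation in \eqref{e:Phi} is $w_a|D_b|\le\phi_b+\beta|D_aD_b|$. Also $\sigma|D_x|\lesssim1$, and $\sigma^2w_aw_b\le(\sigma+|D_a|)(\sigma+|D_b|)\lesssim1$ for regular pairs. Hence $\sigma\Delta\Phi\le\xi$, where
\[
\xi=2\sigma\Re(SVS)_{ab}+C|D_aD_b|+C\sigma|S_{ab}|\sqrt{(1+w_a)(1+w_b)}+2\sigma\sum_x\frac{|S_{xa}S_{xb}|^2}{\phi_x}.
\]
By \eqref{e:mean}, the first term has mean and second moment $O(1/n)$. The third term has mean $O(\sqrt\nu/n)$. The fourth has mean at most $C\sigma n^{-2}\sum_xw_x^2/\phi_x\lesssim\eps^{-10}/n$. We use $\xi/\eps^8$ as a test, with total cost $O(\eps^5L)$.

We also use the tests $2\cdot1_{\chi>1/8}$ and $\theta_{ab}1_{\chi\le1/8}$. Each has cost $O(1/n+\E_n|D_aD_b|)$. A discard raises $\sigma\Phi$ by $O(n^{-1/2})$. Lemma \ref{l:conc}(b) now shows that $\sigma\Phi=o(\eps^8L)$ throughout, so no halt occurs. It also gives the second claim.
\end{proof}

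Near the edges we need one more estimate. It is the reason for taking $r<1$ as in \eqref{e:zeta}.

\begin{lemma}\label{l:Q}
Suppose $\sigma<\eps$. W.o.p., $\sigma^2\|S\|_\HS^2\lesssim\alpha^3L$ at the end of the second stage.
\end{lemma}

\begin{proof}
We follow $\q=\sigma^2\tr Q$ through both stages. Initially $\q=\alpha L+O(1)$. Put $m=\beta\av{|D|}$. In both stages $\av w\lesssim1$ and $\E_n\min\{1,\chi^2\}\lesssim L/n$. Moreover $\sum\sqrt m/n\lesssim\eps^{1/4}$.

Consider a step with $\q\le\alpha L$, and a regular pair. Let $Z=RS_{po}$, with rows $Z_a,Z_b$. By \eqref{e:transfer},
\[
\Delta\tr Q=-Q_{aa}-Q_{bb}+2\Re\tr\big(R(SQ)_{pp}-(R\X-I)Q_{pp}\big)+\tr(Q_{pp}ZZ^*).
\]
We have $Z_a=R_{ab}S_{bo}+R_{aa}S_{ao}$ and $\|S_{bo}\|^2=1-Q_{bb}+O(|S_{ab}|+\beta|D_b|)$. Therefore
\begin{align*}
\|Z_a\|^2&\ge1-\min\{1,Q_{bb}\}-C(|S_{ab}|+\beta|D_b|),\\
\sigma|Z_aZ_b^*|&\lesssim\mathcal Y:=\chi+\sigma|D_a|+\sigma|D_b|+\sigma|(SS^*)_{ab}|.
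\end{align*}
Also $Q_{aa}\le\min\{1,Q_{aa}\}+\beta|D_a|$. It follows that
\begin{equation}\label{e:dq}
\Delta\q\ge-2\sigma^2\min\{1,Q_{aa}\}\min\{1,Q_{bb}\}+\xi,
\end{equation}
where $\xi$ is the following expression plus its image under $a\leftrightarrow b$:
\[
2\sigma^2\Re(SQ)_{ab}-C\sigma^2\big(Q_{aa}(|S_{ab}|+\beta|D_b|)+|D_b||(SQ)_{aa}|\big)-C\big(\sigma|Q_{ab}|+\sigma^2|(SQ)_{ab}|\big)\mathcal Y.
\]

Since $Q\ge0$, we have $\sum_x|(SQ)_{xx}|\lesssim\beta\tr Q$ and $\|Q\|_\HS^2\lesssim\beta^2\tr Q$. So $\sigma Q_{ab}$ and $\sigma^2(SQ)_{ab}$ have second moments $O(L/(n\nu))$. Since $Q\one=0$, the first term has cost $O(L/(n\nu))$. The second term has mean $O(L(\nu^{-1/2}+m)/n)$. For the third we use Cauchy--Schwarz and $\E_n\mathcal Y^21_{\chi\le1/8}\lesssim L/n+\sigma^2m$. Thus
\[
[\xi]\lesssim L(\nu^{-1/2}+\sqrt m)/n.
\]
We use $\xi$ as a test at these steps, with total cost $O(\eps^{1/4}L)$.

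The first term in \eqref{e:dq} has modulus at most $2\eps^2$ and mean at least $-2\q^2/((n-1)\nu)$. By Lemma \ref{l:conc}(a) with $s=1/\eps$, it may be replaced by its mean, with total error $O(\eps L)$. Each erasure changes $\q$ by $O(1)$. So on any interval during which $\q\le\alpha L$, the decrease of $\q$ is at most $\sum2\q^2/(n\nu)+O(\alpha^4L)$.

The sequence $\q^*=\alpha L\nu/(\alpha L+\nu)$ decreases by at least $2(\q^*)^2/(n\nu)$ at each step. By considering the excursions of $\q$ below $\q^*$, we get $\q\ge\q^*-O(\alpha^4L)$. At $\nu=\alpha^2L$ we have $|t|\le\eps^8L$, and hence
\[
\sigma^2\|S\|_\HS^2=\nu-\q+\Im t\le\frac{\nu^2}{\alpha L}+O(\alpha^4L)\lesssim\alpha^3L.\qedhere
\]
\end{proof}

\section{The Third Stage and Proof of Theorem \ref{t:mart}}\label{s:three}

This stage is needed only if $\sigma<\eps$. Put
\[
Y=\|S\|_\HS^2,\qquad\Lambda_n=\frac{\sigma n}{\alpha^{3/4}L},\qquad\Psi=\frac Y{\Lambda_n^2}+\frac\Phi{\Lambda_n},\qquad\tau=\frac{\Lambda_n^2L}n=\frac\nu{\alpha^{3/2}L}.
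\]
At the start $\Lambda_n\asymp\alpha^{5/4}\beta\gg1$ and $\tau\lesssim\sqrt\alpha$. Lemmas \ref{l:second} and \ref{l:Q} give $\Psi\lesssim\sqrt\alpha L$. We take steps as long as $\Lambda_{n-2}\ge1$. In particular $n/\beta$ remains large.

\begin{lemma}\label{l:third}
The third stage can be run so that w.o.p.\ it contributes $o(L)$ to \eqref{e:decomp} and ends with $Y=o(L)$.
\end{lemma}

\begin{proof}
\emph{The rules.} Before each step, as long as $\|S\|>9\Lambda_n$, we compress away the real and imaginary parts of a top right singular vector of $S$. This lowers $Y$ by at least $\|S\|^2$. The change in $S$ has trace norm at most $8\|S\|$, so $\Phi$ rises by at most that much. Thus $\Psi$ drops by at least one.

For the step itself put $\Lambda=\Lambda_{n-2}$ and
\[
u_x=\frac{2w_x}{\Lambda^2}+\frac{\phi_x}\Lambda,\qquad u_*=\max\Big\{\frac{30L}n,\max_xu_x\Big\}\lesssim1.
\]
The step is \emph{heavy} if $u_*>30L/n$, and then we choose $a$ with $u_a=u_*$. Otherwise it is \emph{light}, and $a$ is uniform. We halt if $\Psi>L$ or $\sum_{\rm heavy}u_*>L$. So $\av u\le3L/n$ at each step.

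Let $\varpi=\Lambda^2u_au_b$. Then
\[
|D_aD_b|\le\varpi,\qquad w_a|D_b|\le\Lambda\varpi,\qquad w_aw_b\le\Lambda^2\varpi,\qquad\E_n\big(\varpi+|S_{ab}|^2\big)\lesssim\tau u_*.
\]
We discard the pair if $|S_{ab}|+\varpi>1/8$, by a test of cost $O(\tau u_*)$. Below we consider the other pairs, which are regular.

\emph{One step.} Let $H=S_{op}RS_{po}$ and $T=S_{po}\bar S_{oo}S_{op}$. Then
\[
\Delta Y=-2w_a-2w_b+|D_a|^2+|D_b|^2+2|S_{ab}|^2+2\Re\tr(RT)+\|H\|_\HS^2.
\]
Here $\|H\|_\HS^2\lesssim\Lambda^2\varpi$ and $|T_{xy}|\lesssim\Lambda\sqrt{w_xw_y}$. Moreover,
\[
|T_{ab}-(S\bar SS)_{ab}|\lesssim|S_{ab}|(w_a+w_b)+(|D_a|+|D_b|)|(S\bar S)_{ab}|.
\]
Replacing $\Lambda_n$ by $\Lambda$ raises $\Psi$ by at most $2\av u$. Combining these bounds with \eqref{e:Phi}, we get
\begin{equation}\label{e:Psi}
\Delta\Psi\le2\av u-u_a-u_b+\frac{|D_a|^2+|D_b|^2}{\Lambda^2}+\xi,
\end{equation}
where
\begin{align*}
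\xi={}&\frac{4\Re(S\bar SS)_{ab}}{\Lambda^2}+\frac{2\Re(SVS)_{ab}}\Lambda+C\big(\varpi+|S_{ab}|^2\big)\\
&+Cu_*\Big(|S_{ab}|+\frac{|(S\bar S)_{ab}|}\Lambda\Big)+\frac2\Lambda\sum_x\frac{|S_{xa}S_{xb}|^2}{\phi_x}.
\end{align*}

\emph{The costs.} Let $B$ be one of $S$, $S\bar S/\Lambda$, $SVS/\Lambda$ and $S\bar SS/\Lambda^2$. Row $a$ of $B$ has squared norm $O(w_a)$, so $\E_n|B_{ab}|^2\lesssim\tau u_*$. Given $a$, the mean of $B_{ab}$ is $((B\one)_a-B_{aa})/(n-1)$. Here $|B_{aa}|/n\lesssim\Lambda u_*/n\le\tau u_*$.

The row sums of $\Im S$ vanish, and those of $S\bar SS/\Lambda^2$ equal $\Lambda^{-2}$. The row sum of $SVS/\Lambda$ is $(SV\one)_a/\Lambda$. In a heavy step its modulus is at most $\sqrt{nu_*}\le nu_*/\sqrt L$. In a light step its average over $a$ has modulus at most $1/\Lambda$.

The last term of $\xi$ has mean at most
\[
\frac{C\Lambda u_*}n\max_x\frac{w_x}{\phi_x}\lesssim\frac{\Lambda u_*}{nh}\min\{1,\Lambda^2u_*\}\le\frac{u_*}{\sqrt L}\min\{1,\Lambda^2u_*\},
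\]
and $\Lambda^2u_*\lesssim\tau$ in a light step. Thus both $\xi$ and $\theta_{ab}1_{\chi\le1/8}$ have cost
\begin{equation}\label{e:cost3}
O\Big(\sqrt\tau\,u_*+\frac1{n\Lambda}+\frac{u_*}{\sqrt L}1_{\rm heavy}\Big).
\end{equation}

It remains to treat the other terms of \eqref{e:Psi}. We have $|D_x|^2/\Lambda^2\le\min\{u_x/2,u_x^2\}$. In a heavy step, these terms therefore add up to at most $-u_*/4$. In a light step, $2\av u-u_a-u_b$ is centered, so they have cost $O(u_*^2)=O(\tau u_*)$. We then include them in $\xi$.

We use $\xi$ and $\theta_{ab}1_{\chi\le1/8}$ as tests. The costs \eqref{e:cost3} sum to $O(\alpha^{1/4}L)$. By \eqref{e:erase}, a discarded step raises $\Psi$ by $O(1)$. Lemma \ref{l:conc}(b) shows that w.o.p., at all times,
\[
\Psi+\frac14\sum_{\rm heavy}u_*+\#\{\text{compressions and discards}\}+\Big|\sum_{\rm accepted}\theta_{ab}\Big|=o(L).
\]
So no halt occurs. At the end $\Lambda_n\asymp1$, and hence $Y=o(L)$.
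\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mart}]
By \eqref{e:decomp} and Lemmas \ref{l:U}, \ref{l:phase}, \ref{l:second} and \ref{l:third}, it remains to show that $\Theta(J_n,S)=o(L)$ after the last stage.

If $\sigma\ge\eps$, the second stage ends with $n\le\eps L$. Then \eqref{e:rank} gives $|\Theta(J_n,S)|\le\pi\eps L$.

If $\sigma<\eps$, we have $Y=o(L)$. Let $z_j$ be the eigenvalues of $J_nS$ on $\one^\perp$. Following the segment from $\Pi_n$ to $S$ shows that $\Theta(J_n,S)=\sum_j\Arg(1-z_j)$. We have $|\Arg(1-z)+\Im z|\lesssim|z|^2$ for all $z\ne1$, and $\sum_j|z_j|^2\le Y$. Hence
\[
|\Theta(J_n,S)|\le|\Im\tr J_nS|+CY\le2\Sigma+C'Y,\qquad\Sigma=\sum_{\{x,y\}\in J_n}\min\{1,|S_{xy}|\}.
\]
Given the past, $J_n$ is uniform. It contains $k$ given disjoint edges with probability $\prod_{j<k}(n-1-2j)^{-1}\le(C/n)^k$. Expanding the product below, we get for $s>0$
\[
\E e^{s\Sigma}\le\E\prod_{\{x,y\}\in J_n}(1+e^s|S_{xy}|)\le\exp\Big(\frac{Ce^s}n\sum_{x,y}|S_{xy}|\Big)\le\exp\big(Ce^s\sqrt Y\big).
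\]
Taking $e^s=\sqrt L$ gives $\Sigma=O(L/\log L)$ w.o.p. This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bass} H. Bass. The Ihara--Selberg zeta function of a tree lattice. \emph{Internat. J. Math.} 3, 1992.
\bibitem{BHY} R. Bauerschmidt, J. Huang, and H.-T. Yau. Local Kesten--McKay law for random regular graphs. \emph{Comm. Math. Phys.} 369, 2019.
\bibitem{Ber} N. Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.} 22, 2017.
\bibitem{Bol} B. Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.} 1, 1980.
\bibitem{BHNY} P. Bourgade, C. Hughes, A. Nikeghbali, and M. Yor. The characteristic polynomial of a random unitary matrix: a probabilistic approach. \emph{Duke Math. J.} 145, 2008.
\bibitem{BLZ} P. Bourgade, P. Lopatto, and O. Zeitouni. Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. arXiv:2312.13335.
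\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert, and C. Webb. How much can the eigenvalues of a random Hermitian matrix fluctuate? arXiv:1906.01561.
\bibitem{EYY} L. Erd\H os, H.-T. Yau, and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{Freedman} D. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
\bibitem{Friedman} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.
\bibitem{HHW} Y. He, J. Huang, and X. Wang. Bulk universality of random regular graphs. arXiv:2610.08127.
\bibitem{HK} J. Henheik and A. Knowles. Bernoulli flow for Erd\H os--R\'enyi graphs. arXiv:2609.15566.
\bibitem{HMY1} J. Huang, T. McKenzie, and H.-T. Yau. Optimal eigenvalue rigidity of random regular graphs. arXiv:2405.12161.
\bibitem{HMY2} J. Huang, T. McKenzie, and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
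\bibitem{HY} J. Huang and H.-T. Yau. Spectrum of random $d$-regular graphs up to the edge. arXiv:2102.00963.
\bibitem{Kistler} N. Kistler. Derrida's random energy models: from spin glasses to the extremes of correlated random fields. In \emph{Lecture Notes in Math.} 2143, Springer, 2015.
\bibitem{KS} T. Kottos and U. Smilansky. Chaotic scattering on graphs. \emph{Phys. Rev. Lett.} 85, 2000.
\bibitem{McKay} B. McKay. The expected eigenvalue distribution of a large regular graph. \emph{Linear Algebra Appl.} 40, 1981.
\bibitem{OAI} OpenAI. GOE bulk universality for fixed-degree random regular graphs. Preprint, \texttt{github.com/openai/math}, September 2026.
\bibitem{vSW} P. von Soosten and S. Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24, 2019.
\end{thebibliography}

\end{document}
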